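\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\G}{\mathfrak{g}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

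\numberwithin{equation}{section}

\begin{document}
\title[Diophantine equations in the primes: a short proof]{A short proof of the Cook--Magyar theorem on Diophantine equations in the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\p$ be a system of $r$ integral polynomials of degree $d$. Cook and Magyar proved that the prime solutions of $\p(\x)=\s$ obey the expected asymptotic formula once the Birch rank of $\p$ is large in terms of $r$ and $d$. We give a short proof. It rests on a moment estimate of exponent less than one, valid for arbitrary bounded weights, which comes from three applications of Bessel's inequality. For $d\geq2$ the rank $18r^4(d-1)2^d$ suffices.
\end{abstract}

\maketitle

\section{Background and main results}

Let $\p=(\p_1,\dots,\p_r)$ be integral polynomials of degree $d$ in $\x=(x_1,\dots,x_n)$, and let $\s\in\Z^r$. The solutions of $\p(\x)=\s$ in primes and their powers are counted by
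\[
\mathcal{M}_{\p,\s}(N)=\sum_{\x\in[N]^n,\ \p(\x)=\s}\La(\x),\qquad \La(\x)=\La(x_1)\cdots\La(x_n),
\]
where $\La$ is the von Mangoldt function and $[N]=\{1,\dots,N\}$.

The linear theory runs from Vinogradov's three primes theorem to the work of Green and Tao \cite{GT}. Diagonal equations are the subject of Hua's book \cite{Hua}, and a single quadratic form has been treated by Liu \cite{Liu}, Zhao \cite{Zh} and Green \cite{Gr}, among others. For general systems, the analogue in primes of Birch's theorem \cite{Bi} is due to Cook and Magyar \cite{CM}. They run the circle method on the level sets of auxiliary systems of forms. These are built by an inductive regularization and counted by a theorem of Schmidt, and the rank required is of tower type in $d$.

Two other methods have appeared since. Yamagishi \cite{Y2,Y3} treats a single form, with smooth weights, by decomposing $\La$ in many variables at once. This calls for enlarged major arcs and zero density estimates. Liu and Zhao \cite{LZ} avoid regularization by combining a new mean value inequality with power saving bounds for Weyl sums over primes, and handle nonsingular systems in $n\geq4^{d+2}d^2r^5$ variables. Drawing on both methods, Diao and Yamagishi \cite{DY} reach $n\geq24d^42^d$ for smooth hypersurfaces of degree $d\geq4$. Systems of differing degrees are studied in \cite{Y1,LX}.

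The aim of this paper is to prove the full theorem of Cook and Magyar with much less machinery. Three classical analytic results are quoted: Birch's form of Weyl's inequality, the logarithmic saving of Vinogradov and Hua in one prime variable, and the Siegel--Walfisz theorem. The closest earlier argument is that of Liu and Zhao, and the two are compared in Section 2.

To state the result, let $\f=(\f_1,\dots,\f_r)$ be the degree $d$ part of $\p$. For $d\geq2$ the Birch rank $\B_d(\p)=\B_d(\f)$ is the codimension in $\C^n$ of
\[
V^*_\f=\{\x\in\C^n:\ \operatorname{rank}\,(\partial\f_l/\partial x_i(\x))_{l,i}<r\}.
\]
For $d=1$ we let $\B_1(\p)$ be the least number of variables occurring in a nontrivial linear combination of $\f_1,\dots,\f_r$. Write $U_m=(\Z/m\Z)^*$, and let $M(m)$ be the number of $\x\in U_m^n$ with $\p(\x)\equiv\s\pmod m$. The local densities are
\[
\mu_p(\s)=\lim_{t\to\infty}\frac{p^{tr}M(p^t)}{\phi(p^t)^n},\qquad
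\mu_\infty(N,\s)=\int_{\R^r}\I(\tau)\,e(-N^{-d}\s\cdot\tau)\,d\tau,
\]
where $\I(\tau)=\int_{[0,1]^n}e(\tau\cdot\f(\xi))\,d\xi$. Their convergence is part of the theorem.

\begin{thm}\label{main}
Put $D=dr$, $\chi(r,1)=2r+1$, and $\chi(r,d)=18r^4(d-1)2^d$ for $d\geq2$. If $\B_d(\p)\geq\chi(r,d)$, then for every $c>0$
\[
\mathcal{M}_{\p,\s}(N)=\prod_p\mu_p(\s)\,\mu_\infty(N,\s)\,N^{n-D}+O\big(N^{n-D}(\log N)^{-c}\big),
\]
uniformly in $\s\in\Z^r$. The product $\prod_p\mu_p(\s)$ converges absolutely. It is positive if, for every prime $p$, the system $\p(\x)=\s$ has a nonsingular solution in $p$-adic units.
\end{thm}

With $c=1$ and an unspecified $\chi(r,d)$, this is Theorem 1 of \cite{CM}. The value of $\chi$ is a by-product of the proof, and appears to be new. For one form it is $18(d-1)2^d$, whereas Birch's condition for integer solutions is $\B_d>(d-1)2^d$. For one quadratic form much better bounds are known \cite{Zh,Gr}.

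The largeness of the rank is used only to prove the following estimate, in which primes play no role.

\begin{thm}\label{moment}
If $\B_d(\p)\geq\chi(r,d)$, then uniformly for functions $b_1,\dots,b_n:[N]\to\C$ bounded by $1$,
\[
\int_{[0,1]^r}\Big|N^{-n}\sum_{\x\in[N]^n}b_1(x_1)\cdots b_n(x_n)\,e(\alpha\cdot\p(\x))\Big|^{18/19}d\alpha\lesssim N^{-D}(\log N)^{O(1)}.
\]
\end{thm}

\section{Overview}

Write $L=\log N$, and let $\E$ denote an average. The circle method starts from
\begin{equation}\label{circle}
\mathcal{M}_{\p,\s}(N)=N^n\int_{\T^r}S(\alpha)e(-\alpha\cdot\s)\,d\alpha,\qquad
S(\alpha)=\E_{\x\in[N]^n}\La(\x)e(\alpha\cdot\p(\x)).
\end{equation}
On the minor arcs $\mm$ we use
\begin{equation}\label{split}
\int_\mm|S|\leq\sup_\mm|S|^{1/19}\int_{\T^r}|S|^{18/19}.
\end{equation}
By Theorem \ref{moment} the last integral already supplies the whole factor $N^{-D}$. The supremum therefore has only to save a power of $L$.

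To see where an exponent below one comes from, let $T$ be the normalized sum in Theorem \ref{moment}, and suppose first that $\p$ is a sum of three systems of large rank in disjoint blocks of variables. Then $T=T_1T_2T_3$. Each $\int|T_j|^2$ is $O(N^{-D})$, and by H\"older's inequality so is $\int|T|^{2/3}$.

A general $T$ does not factor in this way, but there is a substitute. Perform the weighted summation over the first $j$ blocks only, and let $\sigma_j(\alpha)$ be the $L^2$ norm of the result in the remaining variables. Then
\[
|T|=\frac{\sigma_1}{\sigma_0}\cdot\frac{\sigma_2}{\sigma_1}\cdot\frac{\sigma_3}{\sigma_2},
\]
and in the model case the three ratios are the $|T_j|$. In general $\sigma_j(\alpha)$ is the inner product of the $j$th weight with a vector of length at most $\sigma_{j-1}(\alpha)$, and these vectors are almost orthogonal as $\alpha$ varies. Bessel's inequality then bounds the mean square of $\sigma_j/\sigma_{j-1}^{2/3}$. The smaller power in the denominator moves the final exponent from $2/3$ to $18/19$. At no point do the terms of $\p$ that mix the blocks have to be analysed.

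The source of the almost orthogonality is an idea of Liu and Zhao \cite[Lemma 4.1]{LZ}: after a square is expanded, Birch's inequality applies at the difference of two frequencies, whatever the lower order terms may be. Their resulting inequality \cite[Proposition 5.1]{LZ} involves powers of the measure of the set of integration. It is therefore used on dyadic shells of minor arcs, together with a bound for sums over primes that saves a power of the height on every shell. The norms $\sigma_j$ and the third block make those bounds unnecessary, along with the balancing of parameters that goes with them. In a related direction, Wang \cite{Wa} has recently counted friable solutions for one form of rank of order $d2^d$, using high moments of an operator and a case division according to the mixed terms.

Two further steps are shortened. The blocks are found by a greedy argument, which needs neither nonsingularity, as in \cite{LZ}, nor a count of irreducible components, as in \cite{CM}. The convergence of the singular series and integral is read off from the minor arc bound, so that no complete exponential sum is estimated.

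\subsection{Outline and Notation}
Section 3 contains the mean value argument, and Section 4 constructs the blocks and proves Theorem \ref{moment}. The minor and major arcs occupy Sections 5 and 6. The proof of Theorem \ref{main} is completed in Section 7.

We write $e(t)=e^{2\pi it}$ and $\T=\R/\Z$. For $\gamma\in\R^r$, the maximum norm is $|\gamma|$ and the distance to $\Z^r$ in this norm is $\|\gamma\|$. In an average $\E$ every coordinate runs over $[N]$, and $\langle u,v\rangle=\E\,u\overline v$, $\|u\|_2^2=\E|u|^2$. The integer $N$ is always large. The notations $X\lesssim Y$ and $X=O(Y)$ are synonymous. Implied constants may depend on the polynomials and on fixed exponents such as $c,C,A$, but not on $N$, $\s$, the frequencies or the weights.

For $I\subseteq[n]$ write $\x=(\y,\z)$ with $\y=(x_i)_{i\in I}$, and put
\[
\f_I(\y,\z)=\f(\y,\z)-\f(\0,\z).
\]
Thus $\f_I$ consists of the monomials of $\f$ that involve a variable from $I$. It is regarded as a system in all $n$ variables.

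\section{A mean value estimate}

For $Q\geq1$ let $\NN(Q)$ be the set of $\gamma\in\T^r$ such that $\|q\gamma\|\leq QN^{-d}$ for some positive integer $q\leq Q$. As $\gamma\mapsto q\gamma$ preserves measure, $\NN(Q)$ has measure $O(Q^{r+1}N^{-D})$. For the rest of this section $d\geq2$.

\begin{thmA}[Birch]
Let $\G$ be a system of $r$ integral forms of degree $d\geq2$ in $n$ variables with $\B_d(\G)\geq\kappa r(d-1)2^{d-1}$, where $\kappa>0$. If $1\leq Q\leq\frac14N^{D/(r+1)}$ and $\gamma\notin\NN(Q)$, then
\[
|\E_\x\,e(\gamma\cdot\G(\x)+P(\x))|\lesssim L^nQ^{-\kappa},
\]
uniformly over real polynomials $P$ of degree less than $d$.
\end{thmA}

This is the Weyl differencing estimate of \cite[Sections 2--3]{Bi}, with a power of $L$ kept in place of $N^\varepsilon$. It is recorded in this form in \cite[Lemma 3.6]{LZ}.\footnote{There the forms have integral symmetric coefficients. Replacing $\G,\gamma,Q$ by $d!\,\G,\gamma/d!,Q/d!$ removes this convention.}

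For $I\subseteq[n]$ define a continuous function on $\T^r$ by
\[
W_I(\gamma)=\sup_{X,P}\ N^{-n}\Big|\sum_{\x\in X}e(\gamma\cdot\f_I(\x)+P(\x))\Big|,
\]
where $X\subseteq[N]^n$ runs over products of intervals and $P$ over real polynomials of degree less than $d$. Call $I$ \emph{good} if
\[
\B_d(\f_I)\geq3r(r+1)(d-1)2^d.
\]
For good $I$ we have
\begin{equation}\label{W}
\int_{\T^r}W_I(\gamma)^{1/6}\,d\gamma\lesssim N^{-D}L^{O(1)}.
\end{equation}
Indeed, the Fourier transform of $\mathbf{1}_X$ has $L^1$ norm $O(L^n)$, and linear phases can be absorbed in $P$. So Theorem A with $\kappa=6(r+1)$ gives $W_I^{1/6}\lesssim L^{O(1)}Q^{-r-1}$ outside $\NN(Q)$. Let $Q_0$ be the largest power of two allowed in that theorem. Then $\NN(1)$, the complement of $\NN(Q_0)$, and each of the $O(L)$ sets $\NN(2Q)\setminus\NN(Q)$ with $Q=1,2,4,\dots,Q_0/2$ contribute $O(N^{-D}L^{O(1)})$ to the integral.

\begin{prop}\label{mean}
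Let $[n]=I_1\cup I_2\cup I_3$ be a partition into good sets, and write $\x=(\y_1,\y_2,\y_3)$ accordingly. If $a_1,a_2,a_3$ are functions bounded by $1$ and
\[
T(\alpha)=\E_\x\,a_1(\y_1)a_2(\y_2)a_3(\y_3)\,e(\alpha\cdot\p(\x)),
\]
then $\int_{\T^r}|T|^{18/19}\lesssim N^{-D}L^{O(1)}$.
\end{prop}

Two lemmas are needed. The first is the version of Bessel's inequality familiar from the large sieve \cite{Bom} and from discrete restriction theory \cite{Bou}.

\begin{lemma}\label{bessel}
Let $(w_\alpha)_{\alpha\in\T^r}$ be a bounded measurable family in a finite dimensional Hilbert space, with $|\langle w_\alpha,w_\beta\rangle|\leq\omega(\alpha-\beta)$. Then for every vector $a$ of norm at most $1$,
\[
\int_{\T^r}|\langle a,w_\alpha\rangle|^2\,d\alpha\leq\int_{\T^r}\omega.
\]
\end{lemma}

\begin{proof}
Put $\psi(\alpha)=\langle a,w_\alpha\rangle$, so that $\int|\psi|^2=\langle a,\int\psi(\alpha)w_\alpha\,d\alpha\rangle$. By the Cauchy--Schwarz inequality and $2|\psi(\alpha)\psi(\beta)|\leq|\psi(\alpha)|^2+|\psi(\beta)|^2$,
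\[
\Big(\int|\psi|^2\Big)^2\leq\iint|\psi(\alpha)\psi(\beta)|\,\omega(\alpha-\beta)\,d\alpha\,d\beta\leq\int|\psi|^2\int\omega.\qedhere
\]
\end{proof}

\begin{lemma}\label{orth}
Let $\x=(\y,\z)$ with $\y=(x_i)_{i\in I}$, and let
\[
v(\y)=\E_\z\,g(\z)e(\alpha\cdot\p(\y,\z)),\qquad v'(\y)=\E_\z\,g'(\z)e(\beta\cdot\p(\y,\z)),
\]
where $g,g'$ are any functions with $\|g\|_2,\|g'\|_2\leq1$. Then $|\langle v,v'\rangle|^2\leq2^nW_I(\alpha-\beta)$.
\end{lemma}

\begin{proof}
We have
\[
\langle v,v'\rangle=\E_{\z,\z'}\,g(\z)\overline{g'(\z')}\ \E_\y\,e\big(\alpha\cdot\p(\y,\z)-\beta\cdot\p(\y,\z')\big).
\]
The Cauchy--Schwarz inequality in $(\z,\z')$ gives
\[
|\langle v,v'\rangle|^2\leq N^{-2n}\sum_{\y,\y',\z,\z'}e\Big(\alpha\cdot\big(\p(\y,\z)-\p(\y',\z)\big)-\beta\cdot\big(\p(\y,\z')-\p(\y',\z')\big)\Big).
\]
Substitute $\z'=\z+\h$ and fix $(\y',\h)$, for which there are at most $(2N)^n$ choices. Then $(\y,\z)$ runs over a product of intervals in $[N]^n$. The phase is a polynomial in $(\y,\z)$, equal to $(\alpha-\beta)\cdot(\f(\y,\z)-\f(\0,\z))$ plus terms of degree less than $d$. Hence the sum over $(\y,\z)$ has modulus at most $N^nW_I(\alpha-\beta)$.
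\end{proof}

\begin{proof}[Proof of Proposition \ref{mean}]
Sum over one block at a time, setting
\[
u_{0,\alpha}=e(\alpha\cdot\p(\x)),\qquad u_{j,\alpha}=\E_{\y_j}\,a_j(\y_j)\,u_{j-1,\alpha},\qquad\sigma_j(\alpha)=\|u_{j,\alpha}\|_2.
\]
Here $u_{j,\alpha}$ is a function of $\y_{>j}=(\y_i)_{i>j}$, and $u_{3,\alpha}$ is the constant $T(\alpha)$. By the Cauchy--Schwarz inequality $1=\sigma_0\geq\sigma_1\geq\sigma_2\geq\sigma_3=|T|$. Put $R_j=\sigma_j^2\sigma_{j-1}^{-4/3}$, with $R_j=0$ where $\sigma_j=0$. We claim that
\begin{equation}\label{R}
\int_{\T^r}R_j\lesssim N^{-D}L^{O(1)}\qquad(j=1,2,3).
\end{equation}

Fix $j$. If $\sigma_j(\alpha)=0$, let $w_\alpha=0$. Otherwise define functions of $\y_j$ by
\[
v_\alpha=\sigma_j(\alpha)^{-1}\,\E_{\y_{>j}}\,u_{j-1,\alpha}\,\overline{u_{j,\alpha}},\qquad w_\alpha=\sigma_{j-1}(\alpha)^{-2/3}\,v_\alpha.
\]
The vector $v_\alpha$ has three properties.
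\begin{enumerate}
\item We have $\E_{\y_j}a_jv_\alpha=\sigma_j(\alpha)$, by the definition of $u_{j,\alpha}$.
\item We have $\|v_\alpha\|_2\leq\sigma_{j-1}(\alpha)$, by the Cauchy--Schwarz inequality in $\y_{>j}$.
\item It has the shape required in Lemma \ref{orth}, with $I=I_j$ and
\[
g=\sigma_j(\alpha)^{-1}\,\overline{u_{j,\alpha}(\y_{>j})}\,\prod_{i<j}a_i(\y_i),\qquad\|g\|_2\leq1.
\]
\end{enumerate}
When $\sigma_j(\alpha)\sigma_j(\beta)\neq0$, properties (2) and (3) give
\[
|\langle w_\alpha,w_\beta\rangle|=\frac{|\langle v_\alpha,v_\beta\rangle|}{(\sigma_{j-1}(\alpha)\sigma_{j-1}(\beta))^{2/3}}\leq|\langle v_\alpha,v_\beta\rangle|^{1/3}\lesssim W_{I_j}(\alpha-\beta)^{1/6},
\]
and in the other case the left side is zero. Also $\|w_\alpha\|_2\leq1$ by (2), and $|\langle\overline{a_j},w_\alpha\rangle|^2=R_j(\alpha)$ by (1). Thus \eqref{R} follows from Lemma \ref{bessel} and \eqref{W}.

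Finally, wherever $T\neq0$ we have
\[
R_1^4R_2^6R_3^9=\sigma_1^8\cdot\sigma_2^{12}\sigma_1^{-8}\cdot\sigma_3^{18}\sigma_2^{-12}=|T|^{18}.
\]
Since $4+6+9=19$, H\"older's inequality yields
\[
\int|T|^{18/19}\leq\Big(\int R_1\Big)^{4/19}\Big(\int R_2\Big)^{6/19}\Big(\int R_3\Big)^{9/19}\lesssim N^{-D}L^{O(1)}.\qedhere
\]
\end{proof}

\section{A decomposition of the variables}

It remains to find three good blocks. As in \cite[Section 4]{CM}, this is done by selecting columns of the Jacobian matrix.

\begin{prop}\label{decomp}
Let $d\geq2$ and let $k$ be a positive integer. If $\B_d(\f)\geq3r^2k$, there is a partition $[n]=I_1\cup I_2\cup I_3$ with $\B_d(\f_{I_j})\geq k-r+1$ for each $j$.
\end{prop}

For $\la\in\C^r$ and $I\subseteq[n]$, let $\rho(\la,I)$ be the codimension of the cone
\[
Z(\la,I)=\{\x\in\C^n:\ \partial(\la\cdot\f)/\partial x_i\,(\x)=0\text{ for all }i\in I\}.
\]
Let $\Gamma(I)\subseteq\C^r$ be the span of those $\la$ for which $\rho(\la,I)<k$. Note that $\Gamma(\emptyset)=\C^r$, and that $\Gamma(I)$ can only shrink as $I$ grows.

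\begin{lemma}\label{rho}
The following hold.
\begin{enumerate}
\item $\rho(\la,I\cup K)\leq\rho(\la,I)+\rho(\la,K)$, and $\rho(\la,\{i\})\leq1$.
\item If $\la\in\Gamma(I)$, then $\rho(\la,I)\leq r(k-1)$.
\item If $\la\neq0$, then $\rho(\la,[n])\geq\B_d(\f)$.
\item If $\Gamma(I)=\{0\}$, then $\B_d(\f_I)\geq k-r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every irreducible component of a cone passes through the origin. By the affine dimension theorem \cite[Proposition I.7.1]{Har}, codimension is therefore subadditive under intersections of cones. This gives (1), as $Z(\la,\{i\})$ is defined by one form. In (2), $\la$ is a combination of at most $r$ vectors $\la'$ with $\rho(\la',I)\leq k-1$, and $Z(\la,I)$ contains the intersection of the cones $Z(\la',I)$. Part (3) holds because $Z(\la,[n])\subseteq V_\f^*$.

For (4), consider the variety of pairs $([\la],\x)\in\mathbb{P}^{r-1}\times\C^n$ with $\x\in Z(\la,I)$. Its fibres over $\mathbb{P}^{r-1}$ have dimension at most $n-k$, so its dimension is at most $n-k+r-1$. Its projection to $\C^n$ contains $V^*_{\f_I}$, because $\partial\f_I/\partial x_i=\partial\f/\partial x_i$ for $i\in I$.
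\end{proof}

\begin{proof}[Proof of Proposition \ref{decomp}]
Start with $I_1=I_2=I_3=\emptyset$. At any stage, call a set $K$ of unassigned indices \emph{useful} if $\Gamma(I_j\cup K)\neq\Gamma(I_j)$ for some $j$, and \emph{useless} otherwise. As long as a useful set exists, choose one of least size and add it to an $I_j$ for which it makes $\Gamma(I_j)$ smaller. Each step lowers $\sum_j\dim\Gamma(I_j)$, which is initially $3r$, so the process stops.

Suppose that at the end some $\Gamma(I_j)$ contains a vector $\la\neq0$. Then there were at most $3r-1$ steps, and $\la$ belonged to $\Gamma(I_j)$ throughout. If $K$ was useless at some stage, then at that stage
\[
\la\in\Gamma(I_j)=\Gamma(I_j\cup K)\subseteq\Gamma(K),
\]
so $\rho(\la,K)\leq r(k-1)$. By minimality, each chosen set consisted of a useless set and one more index. The indices left over at the end also form a useless set. Hence $[n]$ is a union of at most $3r$ such sets and at most $3r-1$ single indices, and Lemma \ref{rho} gives
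\[
\B_d(\f)\leq\rho(\la,[n])\leq3r^2(k-1)+3r-1<3r^2k.
\]
This contradicts the hypothesis. So $\Gamma(I_j)=\{0\}$ for all $j$. Add the leftover indices to $I_1$ and apply Lemma \ref{rho}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
For $d\geq2$ take $k=6r^2(d-1)2^d$. Then $3r^2k=\chi(r,d)$ and $k-r+1\geq3r(r+1)(d-1)2^d$. Proposition \ref{decomp} provides three good blocks, and Proposition \ref{mean} applies with $a_j(\y_j)=\prod_{i\in I_j}b_i(x_i)$.

For $d=1$ the hypothesis says that the coefficient matrix of $\f$ still has rank $r$ after any $2r$ columns are deleted. We can thus pick, one after another, three disjoint sets of $r$ independent columns. The normalized sum $T$ factors over the variables, so $|T|\leq|T_1T_2T_3|\leq1$, where $T_j$ is the factor belonging to the $j$th set. The $N^r$ frequencies of $T_j$ are distinct, so $\int|T_j|^2\leq N^{-r}$ by Parseval's identity. By H\"older's inequality $\int|T|^{18/19}\leq\int|T_1T_2T_3|^{2/3}\leq N^{-r}$.
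\end{proof}

\section{The minor arcs}

From now on $\B_d(\p)\geq\chi(r,d)$. The major arcs $\MM(Q)\subseteq\T^r$ consist of the points
\[
\ba/q+N^{-d}\tau,\qquad1\leq q\leq Q,\quad\ba\in(\Z/q\Z)^r,\quad\gcd(\ba,q)=1,\quad|\tau|\leq Q,
\]
and the minor arcs $\mm(Q)$ are their complement. Note that $\NN(Q)\subseteq\MM(Q)$.

\begin{prop}\label{minor}
For every $c>0$ there is $C>0$ such that
\[
\int_{\mm(L^C)}|S(\alpha)|\,d\alpha\lesssim N^{-D}L^{-c}.
\]
\end{prop}

The information about primes needed here is the classical estimate in one variable; see \cite[Theorem 10 and Lemma 10.8]{Hua}.

\begin{thmB}[Vinogradov, Hua]
Given $d\geq1$ and $A>0$, there is $C>0$ with the following property for large $N$. If $P(x)=\beta x^d+\beta_{d-1}x^{d-1}+\dots+\beta_0$ has real coefficients and $|\E_x\,\La(x)e(P(x))|\geq L^{-A}$, then $\|q\beta\|\leq L^CN^{-d}$ for some positive integer $q\leq L^C$.
\end{thmB}

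The next lemma extends this to $S$. The division into pure and mixed monomials is taken from Claim 1 in \cite[Section 5]{CM}.

\begin{lemma}\label{point}
For every $A>0$ there is $C>0$ such that $|S(\alpha)|\leq L^{-A}$ for all $\alpha\notin\NN(L^C)$.
\end{lemma}

\begin{proof}
Suppose $|S(\alpha)|>L^{-A}$, and let $\beta$ be the coefficient of any monomial $x_{i_1}\cdots x_{i_d}$ in $\alpha\cdot\f$. We first show that
\begin{equation}\label{beta}
\|q\beta\|\leq L^{O(1)}N^{-d}\quad\text{for some positive integer }q\leq L^{O(1)}.
\end{equation}
If $i_1=\dots=i_d$, this follows from Theorem B on fixing the other variables suitably.

Otherwise $d\geq2$. Let $\Phi(\x)=L^{-n}\La(\x)e(\alpha\cdot\p(\x))$ on $[N]^n$, and $\Phi=0$ elsewhere, so that $|\Phi|\leq1$. With $\be_i$ the standard basis vectors,
\[
N^nL^{-n}S(\alpha)=\sum_{\x\in\Z^n}\E_{h_1,\dots,h_d}\,\Phi(\x+h_1\be_{i_1}+\dots+h_d\be_{i_d}).
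\]
Only $O(N^n)$ points $\x$ contribute, so for one of them the average has modulus $\gtrsim L^{-A-n}$. Fix this $\x$. The phase is now a polynomial of degree at most $d$ in $\h=(h_1,\dots,h_d)$. Its only term that involves every $h_t$ is $\ell\beta h_1\cdots h_d$, where $\ell=\partial_{i_1}\cdots\partial_{i_d}(x_{i_1}\cdots x_{i_d})$ is a positive integer. Each of the $n$ factors $L^{-1}\La\mathbf{1}_{[N]}$ also omits some $h_t$, since the indices $i_t$ are not all equal. So the function being averaged is $e(\ell\beta h_1\cdots h_d)\prod_{t=1}^dF_t(\h)$, where $|F_t|\leq1$ and $F_t$ does not depend on $h_t$. Removing the $F_t$ by $d$ applications of the Cauchy--Schwarz inequality (the box norm inequality, see \cite[Appendix B]{GT}) gives
\[
L^{-2^d(A+n)}\lesssim\E_{\h,\h'}\,e\big(\ell\beta(h_1-h_1')\cdots(h_d-h_d')\big).
\]
Fix $\h'$ so that the average over $\h$ is at least this large in modulus. Theorem A, applied to the single form $\ell h_1\cdots h_d$ of positive rank with $Q$ a large power of $L$, now gives \eqref{beta}.

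As $\B_d(\f)>0$, the forms $\f_1,\dots,\f_r$ are linearly independent. Hence there is a positive integer $\Delta$, depending only on $\f$, such that every coordinate of $\Delta\alpha$ is a fixed integer combination of the coefficients $\beta$. Let $q'$ be $\Delta$ times the product of their denominators in \eqref{beta}. Then $q'\leq L^{O(1)}$ and $\|q'\alpha\|\leq L^{O(1)}N^{-d}$, so $\alpha\in\NN(L^C)$ for a suitable $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
Theorem \ref{moment} with $b_i=\La/L$ gives $\int|S|^{18/19}\lesssim N^{-D}L^{c_0}$ for some constant $c_0>0$. Insert this in \eqref{split}, and use Lemma \ref{point} with $A=19(c+c_0)$.
\end{proof}

\section{The major arcs}

This part of the argument is standard. Put
\[
G(\ba,q)=\phi(q)^{-n}\sum_{\bg\in U_q^n}e(\ba\cdot\p(\bg)/q).
\]

\begin{lemma}\label{approx}
Let $A,C>0$. For $q\leq L^C$, $\ba\in\Z^r$ and $|\tau|\leq L^C$,
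\[
S(\ba/q+N^{-d}\tau)=G(\ba,q)\,\I(\tau)+O(L^{-A}).
\]
\end{lemma}

\begin{proof}
Cut $(0,N]^n$ into $H^n$ equal cubes, where $H=\lceil L^{A+C}\rceil$. If $\x$ lies in the cube with centre $N\xi$, then $N^{-d}\tau\cdot\p(\x)=\tau\cdot\f(\xi)+O(L^{-A})$. Since $\E_\x\La(\x)\lesssim1$, making this replacement changes $S$ by $O(L^{-A})$. The Siegel--Walfisz theorem \cite[Chapter 22]{Da} gives, for every fixed $A'$, every interval $Y\subseteq(0,N]$ and every residue $g$,
\[
\sum_{x\in Y,\ x\equiv g\ (q)}\La(x)=\mathbf{1}_{g\in U_q}\frac{|Y|}{\phi(q)}+O(NL^{-A'}).
\]
So the points $\x\equiv\bg\pmod q$ of one cube have total weight
\[
\mathbf{1}_{\bg\in U_q^n}\,N^nH^{-n}\phi(q)^{-n}+O(N^nL^{-A'}).
\]
Sum over the $(Hq)^n\leq L^{O(1)}$ pairs of a cube and a class, taking $A'$ large. Up to $O(L^{-A})$ we obtain $G(\ba,q)H^{-n}\sum_\xi e(\tau\cdot\f(\xi))$, and the Riemann sum here equals $\I(\tau)+O(L^{-A})$.
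\end{proof}

In what follows $\ba$ runs over the classes modulo $q$ with $\gcd(\ba,q)=1$. Define
\begin{gather*}
B(\s,q)=\sum_\ba G(\ba,q)e(-\ba\cdot\s/q),\qquad J(Q)=\int_{|\tau|\leq Q}\I(\tau)e(-N^{-d}\s\cdot\tau)\,d\tau,\\
\Omega(Q)=\Big(\sum_{q\leq Q}\sum_\ba|G(\ba,q)|\Big)\int_{|\tau|\leq Q}|\I(\tau)|\,d\tau.
\end{gather*}
Let $Q\geq1$ be at most a fixed power of $L$. The centres of the boxes making up $\MM(Q)$ are at least $Q^{-2}$ apart, so the boxes are disjoint, and their total measure is at most $N^{-D}L^{O(1)}$. Integrating Lemma \ref{approx}, with and without absolute values, we find for every $A>0$ that
\begin{align}
N^D\int_{\MM(Q)}|S(\alpha)|\,d\alpha&=\Omega(Q)+O(L^{-A}),\label{absmajor}\\
N^D\int_{\MM(Q)}S(\alpha)e(-\alpha\cdot\s)\,d\alpha&=J(Q)\sum_{q\leq Q}B(\s,q)+O(L^{-A}).\label{major}
\end{align}

\section{The singular series}

The function $\Omega$ does not depend on $N$, so we may choose $N$ to suit $Q$. Birch \cite[Section 5]{Bi} uses the same freedom to bound $\I(\tau)$ pointwise; here it is applied to the whole minor arc integral.

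\begin{lemma}\label{tail}
The limit $\Omega(\infty)=\lim_{Q\to\infty}\Omega(Q)$ is finite, and $\Omega(\infty)-\Omega(Q)\lesssim Q^{-\delta}$ for some $\delta>0$.
\end{lemma}

\begin{proof}
Let $C$ correspond to $c=1$ in Proposition \ref{minor}. Given a large $Q$, take $N=\lfloor\exp(Q^{1/C})\rfloor$, so that $L^C\leq Q\leq2L^C$. Then $\MM(2Q)\setminus\MM(Q)\subseteq\mm(L^C)$, and \eqref{absmajor} gives
\[
\Omega(2Q)-\Omega(Q)\leq N^D\int_{\mm(L^C)}|S|+O(L^{-1})\lesssim L^{-1}\lesssim Q^{-1/C}.
\]
Since $\Omega$ is nondecreasing, summing over $Q,2Q,4Q,\dots$ proves the lemma with $\delta=1/C$.
\end{proof}

Both factors of $\Omega(Q)$ are nondecreasing, and they are positive because $G(\0,1)=\I(0)=1$. Hence both are bounded. It follows that the integral $\mu_\infty(N,\s)$ and the series $\mathfrak{S}(\s)=\sum_{q\geq1}B(\s,q)$ converge absolutely, and that
\begin{equation}\label{complete}
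\Big|\mathfrak{S}(\s)\mu_\infty(N,\s)-J(Q)\sum_{q\leq Q}B(\s,q)\Big|\leq\Omega(\infty)-\Omega(Q)\lesssim Q^{-\delta}.
\end{equation}

\begin{lemma}\label{local}
The limits $\mu_p(\s)$ exist, and $\mathfrak{S}(\s)=\prod_p\mu_p(\s)$ with absolute convergence. If $\p(\x)=\s$ has a nonsingular solution in $p$-adic units for every $p$, then $\mathfrak{S}(\s)>0$.
\end{lemma}

\begin{proof}
For $q\mid m$ the reduction $U_m\to U_q$ is a surjective homomorphism. Writing fractions with denominator $m$ in lowest terms, we get
\[
\sum_{q\mid m}B(\s,q)=\phi(m)^{-n}\sum_{\mathbf{b}\in(\Z/m\Z)^r}\ \sum_{\bg\in U_m^n}e\big(\mathbf{b}\cdot(\p(\bg)-\s)/m\big)=\frac{m^rM(m)}{\phi(m)^n}.
\]
The right side is multiplicative by the Chinese remainder theorem, and so is $B(\s,\cdot)$ by M\"obius inversion. Taking $m=p^t$ shows that $\mu_p(\s)=\sum_{t\geq0}B(\s,p^t)$. The absolute convergence of $\mathfrak{S}(\s)$ now gives the product formula and $\sum_p|\mu_p(\s)-1|<\infty$.

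For positivity it therefore suffices to treat each factor. At a nonsingular solution in units, some $r\times r$ minor of the Jacobian of $\p$ has finite valuation $\nu$. Change the other $n-r$ coordinates by arbitrary multiples of $p^{2\nu+1}$. By Hensel's lemma, the $r$ coordinates of the minor can be changed by multiples of $p^{\nu+1}$ so as to restore a solution, which again consists of units. Thus $M(p^t)\geq p^{(t-2\nu-1)(n-r)}$ for $t>2\nu$, and $\mu_p(\s)\geq p^{-(2\nu+1)(n-r)}>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $c$, take $Q=L^C$, with $C\geq c/\delta$ large enough for Proposition \ref{minor}. Split the integral in \eqref{circle} into $\MM(Q)$ and $\mm(Q)$. Proposition \ref{minor}, \eqref{major} and \eqref{complete} give
\[
\mathcal{M}_{\p,\s}(N)=\mathfrak{S}(\s)\mu_\infty(N,\s)N^{n-D}+O(N^{n-D}L^{-c}),
\]
with a constant independent of $\s$. Lemma \ref{local} supplies the remaining assertions.
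\end{proof}

\section{Further remarks}

The numbers $18$ and $19$ have no special meaning. With $t$ blocks, and $\theta\in(0,1)$ in place of $2/3$, the proof of Proposition \ref{mean} gives the exponent $2/(1+\theta+\dots+\theta^{t-1})$, provided each $\f_{I_j}$ has rank at least $r(r+1)(d-1)2^d/(1-\theta)$. The proof of Proposition \ref{decomp} yields $t$ blocks when $\B_d(\f)\geq tr^2k$. So every positive exponent is admissible once the rank is large enough, and three is the least number of blocks for which this argument gives an exponent below one.

We have not tried to optimize $\chi(r,d)$. Its dependence on $d$ enters only through \eqref{W}, which is a statement about unweighted sums over the integers. Any reduction in the rank needed for \eqref{W} would carry over directly to Theorem \ref{main}.

\end{document}
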